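\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fP}{\mathfrak{P}}
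\newcommand{\norm}{\mathbf{N}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\title[Heights on Moduli of Virtual Abelian Varieties]{Heights of Rational Points on Moduli Curves of Virtual Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rational points on Atkin-Lehner quotients of Shimura curves give Abelian varieties of $\GL_2$-type that are isogenous to their Galois conjugates. We bound the heights of these points for the curves attached to eight arithmetic triangle groups. If the level is square-free, has large norm $N$, and is composed of primes satisfying a congruence condition, then every non-CM rational point has height at most $N^8$. The bound is effective and unconditional, and it is uniform in the number of prime factors of the level. The curves have no cusps, and every factor of their Jacobians has odd functional equation. The proof makes Vojta's method effective by using a CM point as the first of its two points.
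\end{abstract}
\maketitle

\section*{Introduction}

An Abelian variety is called $k$-virtual if it is isogenous to each of its conjugates over $k$, compatibly with endomorphisms. Ribet \cite{Ribet} related $\Q$-virtual elliptic curves to Abelian varieties of $\GL_2$-type. Elkies \cite{Elkies} showed that they come from rational points on the quotients $X_0^*(N)$ of modular curves by all Atkin-Lehner involutions, and conjectured that for large $N$ these points are cusps or CM points. Guitart-Molina \cite{GM} and Wu \cite{Wu} constructed the corresponding moduli spaces for Abelian varieties of $\GL_2$-type. Wu showed that many of them are of general type and appealed to Lang's conjecture for the scarcity of their rational points.

Controlling these points is hard even for curves. On a full Atkin-Lehner quotient every eigenform has odd functional equation. The Mordell-Weil rank should therefore be at least the genus, with no quotient of rank zero, and the methods of Mazur and Chabauty do not apply. Quadratic Chabauty treats one level at a time; see \cite{ADK,AHS}. The height bounds that are uniform in the level avoid this case. Bilu-Parent \cite{BP} need cusps and integrality, and Parent's conditional bound for quadratic points on $X_0(p)$ \cite{Parent} excludes precisely the points coming from $X_0^*(p)(\Q)$. Alp\"oge's method \cite{Alpoge} needs an Abelian scheme over the curve.

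In this paper we prove a polynomial height bound for eight infinite families of full Atkin-Lehner quotients. Let $\Gamma$ be one of the arithmetic triangle groups
\begin{gather*}
(2,3,14),\quad (2,3,16),\quad (2,3,18),\quad (2,4,18),\\
(2,5,20),\quad (2,3,24),\quad (2,3,30),\quad (2,5,30),
\end{gather*}
and let $u$ be the last entry of its signature. Put $K=\Q(\zeta_u)$ and let $F$ be the maximal real subfield of $K$. The Shimura curve $X_0$ of $\Gamma$ is defined over $F$. Fix the coordinate $j\colon X_0\cong\mathbb{P}^1$ that sends its three elliptic points to $0,1,\infty$.

\begin{defn}
An ideal $\fn$ of $\cO_F$ is \emph{admissible} if it is square-free and each of its prime factors has norm $\equiv 1\pmod u$.
\end{defn}

Let $X_0(\fn)\to X_0$ be the cover with $\Gamma_0(\fn)$-level structure, and let $X_0^*(\fn)$ be its quotient by all the involutions $w_\fp$ with $\fp\mid\fn$. After the choice of an auxiliary CM field, a finite cover of $X_0$ parametrises Abelian varieties of $\GL_2$-type, and Hecke correspondences induce isogenies \cite{Shimura}. The rational points of $X_0^*(\fn)$ thus give Abelian varieties that are virtual over a fixed number field.

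\begin{thm}\label{thm:main}
There is an effectively computable $N_0$ with the following property. Let $\fn$ be admissible of norm $N\ge N_0$, and let $x\in X_0^*(\fn)(K)$ be a point that is not elliptic. Then every point $x_1\in X_0(\fn)$ above $x$ satisfies
\[
h(j(x_1))\le N^8,
\]
where $h$ is the absolute logarithmic Weil height.
\end{thm}

Elliptic points are CM points, so the bound holds for every non-CM point over $F$ or $K$. The theorem does not show that such points are absent, and it does not cover the classical curves $X_0^*(N)$; see Remark~\ref{rmk:limits}.

The preprints \cite{R1,R2} report an announcement by OpenAI of the Bombieri-Lang conjecture and of an effective Vojta conjecture for points of bounded degree. We have not seen that work and do not use it. It would give an effective bound on each single curve, and it should settle Elkies's conjecture for levels with a bounded number of prime factors. If $\fn$ has $r$ prime factors, however, $j(x_1)$ can have degree $2^r$ over $K$, so a statement in bounded degree does not by itself give Theorem~\ref{thm:main}.

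We now describe the proof. Vojta's inequality \cite{Vojta91} says that a curve cannot contain two large points, one much larger than the other, that point in the same direction in the Mordell-Weil group. It gives a height bound only if a first large point is known. This is the Thue-Siegel principle, which Bombieri \cite{Bombieri} made effective for certain algebraic numbers. Our first point is the elliptic point $y$ of order $u$. Wherever $y$ has a non-zero component the Mordell-Weil rank is one over the Hecke field, so a real Hecke operator carries $x$ to a multiple of $y$. Real endomorphisms have been combined with Vojta's inequality before, for example by R\'emond-Viada \cite{RV}.

The difficulty is that $y$ is small. The explicit Vojta inequality of Yu-Yuan-Zhou \cite{YYZ26} asks that the first point have height at least a large multiple of $g^{14/3}\omega^2$, where $g$ is the genus and $\omega^2$ is the arithmetic self-intersection of the canonical bundle. The height of $y$ has the order of $\omega^2/g$. We lower the threshold to nine times the height of the curve. As in \cite{YuanVojta,YYZ26} we use Yuan's arithmetic Siu inequality. The main new points are the choice of the Vojta bundle, whose metric is weighted by the Hecke components of $y$, and a sharp upper bound for the height of the curve with respect to these weights. The latter comes from the Gross-Zagier formula and a first moment of $L$-functions, in the spirit of Ricotta-Templier \cite{RT}. The point $y$ passes the threshold when $u>27/2$.

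Sec.~\ref{sec:curves} sets up the curves and computes the height of $y$. Sec.~\ref{sec:forms} shows that certain CM points have their height spread evenly over the eigenforms. Sec.~\ref{sec:vojta} proves the required form of Vojta's inequality and deduces Theorem~\ref{thm:main}.

\section{Shimura Curves and Their Heights}\label{sec:curves}

Throughout, $\fn$ is admissible with $r$ prime factors, $N=\norm\fn$ tends to infinity, and $p=\norm\fp$ for $\fp\mid\fn$. Implied constants and the functions $o(1)$ are effective and depend only on $\Gamma$. Note that $C^r=N^{o(1)}$ for every fixed $C$. Heights, arithmetic intersection numbers and sums over places are normalised to be invariant under extension of the base field. We put
\[
\ell=\frac{\log N}{[F:\Q]}.
\]

\subsection{The Curves}\label{sec:setup}

By Takeuchi \cite{Takeuchi}, $\Gamma$ is the orientation-preserving normaliser of an Eichler order $\cO$ in a quaternion algebra $B$ over $F$ that is split at one real place. The data are as follows, where $\fl_q$ is the prime of $F$ above $q$.
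\begin{center}
\begin{tabular}{|c|c|c||c|c|c|}
\hline
$\Gamma$ & discriminant & level & $\Gamma$ & discriminant & level\\
\hline
$(2,3,14)$ & $1$ & $\fl_7$ & $(2,5,20)$ & $\fl_2$ & $1$\\
$(2,3,16)$ & $\fl_2$ & $1$ & $(2,3,24)$ & $\fl_2$ & $1$\\
$(2,3,18)$ & $1$ & $\fl_3$ & $(2,3,30)$ & $\fl_5$ & $1$\\
$(2,4,18)$ & $\fl_2\fl_3$ & $1$ & $(2,5,30)$ & $\fl_3$ & $1$\\
\hline
\end{tabular}
\end{center}
Let $S$ be the set of primes listed for $\Gamma$. None of them splits in $K$, and they include the primes ramified in $K/F$. The fields $K$ and $F$ have class number one, and the group of roots of unity of $K$ is $\mu_u$.

Let $G=B^\times/F^\times$ and let $U\subset G(\A_{F,f})$ be the normaliser of $\widehat\cO$. An element of order $u$ of $\Gamma$ is represented by $1+\zeta_u$ for an embedding $K\subset B$. Let $z_0$ be its fixed point and put $T=K^\times/F^\times$. The unit $\zeta_u$ normalises $\cO$, so $\cO_K\subset\cO$. At a prime dividing the level of $\cO$, the element $1+\zeta_u$ is a uniformiser of $K$. Hence $T(\A_{F,f})\cap U$ is the maximal compact subgroup, and $T(F_v)\subset U_v$ for $v\in S$. The narrow Hilbert class field of $F$ lies in $K$, and $U_v$ contains an element whose norm is a uniformiser for $v\in S$. Thus the Shimura curve $X_0$ of level $U$ is geometrically connected.

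Each $\fp\mid\fn$ splits in $K$ as $\fP\bar\fP$. The group $U_\fp$ is the stabiliser of a vertex $o$ on the apartment of $T$ in the tree at $\fp$. Choose an edge of this apartment at $o$. Let $U_1$ (resp.\ $U^*$) be obtained from $U$ by replacing each $U_\fp$ with the pointwise (resp.\ setwise) stabiliser of this edge. The corresponding curves are $X_1=X_0(\fn)$ and $X=X_0^*(\fn)$. We have maps
\[
X_0\xleftarrow{\ \beta\ }X_1\xrightarrow{\ q\ }X,\qquad \deg\beta=\prod_{\fp\mid\fn}(p+1),\qquad \deg q=2^r.
\]

Let $y_0=[z_0,1]\in X_0$. The divisor $\beta^*y_0$ is the sum of the points $[z_0,k]$ for $k\in U/U_1$. Write $P_k$ for their images in $X$, and put $y=P_1$. A coset $k$ is a choice of an edge at $o$ for each $\fp$. The group $T(F)\cap U\cong\mu_u$ fixes the two edges of the apartment and permutes the others freely. A generator of $\fP$ translates the apartment at $\fp$ by one step and is a unit at the other primes. It follows that the $2^r$ points of order $u$ on $X_1$ form one Atkin-Lehner orbit. Hence $y\in X(F)$. Write $e_P$ for the order of the stabiliser of $P\in X$. Then $e_y=u$. The other $P_k$ have $e_{P_k}=1$, because the torsion of $T(F)$ is $\mu_u$.

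Let $g$ be the genus of $X$. Put
\[
\omega=K_X+\sum_P(1-1/e_P)P,\qquad d=\deg\omega,\qquad \xi=\omega/d.
\]
Define $\omega_0$ and $\omega_1$ on $X_0$ and $X_1$ in the same way, so that $q^*\omega=\omega_1=\beta^*\omega_0$ on the generic fibre. The elliptic points of $X$ have CM by $O(2^r)$ orders of discriminant $O(N)$. By Eichler's count of optimal embeddings there are at most $N^{1/2+o(1)}$ of them. Therefore
\begin{equation}\label{eq:genus}
d=(2+o(1))g=N^{1+o(1)}.
\end{equation}

Let $f$ run over an orthonormal basis of $H^0(X_{\mathbb C},\Omega^1)$ consisting of eigenforms for the Hecke operators prime to $S\fn$. Let $\pi_f$ be the associated cuspidal representation of $\mathrm{PGL}_2(\A_F)$, and let $\lambda_f(\fb)$ be its normalised Hecke eigenvalues. The finite components of $\pi_f$ are unramified or special, and they are tempered \cite{Blasius}. Let $\fm_f$ be the product of the primes $\fp\mid\fn$ at which $\pi_f$ is special. Since $X_0$ has genus $0$, we have $\fm_f\ne1$. In particular $\pi_f$ has no CM.

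Each local space of $U^*$-invariants is a line. At an unramified component with Iwahori level, it is spanned by the sum of the spherical vectors at the two ends of the edge. So the $\pi_f$ are distinct, and the Hecke algebra in $\End(J)\otimes\R$ is $\R^g$, where $J$ is the Jacobian of $X$.

\subsection{N\'eron-Tate Heights}\label{sec:NT}

Identify $P\in X(\bar F)$ with $P-\xi\in J(\bar F)\otimes\R$. Let $|P|^2=\langle P,P\rangle$ be the N\'eron-Tate height attached to the theta divisor. The Hecke algebra gives an orthogonal decomposition $P=\sum_fP_f$.

Nekov\'a\v{r}'s form of the theorem of Kolyvagin and Logachev \cite[Theorem~3.2]{Nekovar} says the following. If the trace to $K$ of a point with CM by $K$ has infinite order in a non-CM simple quotient $A$ of the Jacobian of a Shimura curve, then $A(K)\otimes\Q$ has dimension one over the Hecke field. Thus
\begin{equation}\label{eq:rank}
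y_f\neq0\quad\Longrightarrow\quad (J(K)\otimes\R)_f=\R\,y_f.
\end{equation}

We use adelic line bundles \cite{Zhang95,YZ} and their real linear combinations. Let $\Theta_f$ be the pull-back to $X$ of the canonically metrised symmetric bundle on $J$ with height function $|P_f|^2$. It is nef of degree one. Its curvature at an infinite place is $\frac i2f\wedge\bar f$, for the corresponding unit eigenform at that place. Put $\Theta=\sum_f\Theta_f$. For $a\in J(\bar F)\otimes\R$, let $F_a$ be the flat bundle with height function $2\langle a,P\rangle$.

The Hodge index theorem \cite{YZ} gives, for an integrable bundle $D$ of degree zero on $X$ with class $[D]\in J(\bar F)\otimes\R$,
\begin{equation}\label{eq:hodge}
-D^2=2\,|[D]|^2+\sum_vE_v(c_1(D)).
\end{equation}
Here $E_v\ge0$ is the Dirichlet energy of a measure of total mass zero.

\subsection{The Hodge Bundle}\label{sec:hodge}

Fix two primes of $F$ outside $S$ that are inert in $K$. When working at a place $v$, let $\fq\ne v$ be one of them. Let $U'\subset U$ be the image of $\widehat\cO^\times$ away from $\fq$ and a fixed small principal congruence subgroup at $\fq$. Let $Y_0$ and $Y$ be the possibly disconnected curves of levels $U'$ and $U'\cap U_1$. Then $Y\to Y_0$ is \'etale, and $Y\to X$ is Galois with ramification indices $e_P$. We use the following facts, due to Carayol, Cerednik and Drinfeld; see \cite{Carayol,Zhang01,Nekovar}.

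\begin{enumerate}
\item[(M1)] The curve $Y_0$ has a semistable model at $v$, which is smooth if $v\notin S$. Adding level structure prime to $v$ gives a finite \'etale cover of this model.
\item[(M2)] Let $v=\fp\mid\fn$, and let $Y^\fp$ be $Y$ with the level at $\fp$ removed. Then $Y$ has a regular model whose special fibre consists of two copies of that of $Y^\fp$. They cross transversally at the supersingular points and are exchanged by $w_\fp$. One maps isomorphically to the fibre of $Y^\fp$. The other, $C_\fp$, maps purely inseparably with degree $p$. Points with CM by $K$ have ordinary reduction. The special fibre has the same shape at a prime dividing the level of $\cO$.
\item[(M3)] If $B$ is ramified at $v$, the dual graph of $Y$ is an arithmetic quotient of the tree at $v$. Its adjacency operator is the Hecke operator at $v$ for a totally definite quaternion algebra over $F$.
\end{enumerate}
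The supersingular points in (M2), and the vertices and edges in (M3), are double cosets for a totally definite quaternion algebra $B'$ over $F$. Their stabilisers in $\Gal(Y/X)$ are finite subgroups of $B'^\times/F^\times$, so they have bounded order.

At each infinite place, $X$ is the quotient of the upper half plane by a congruence arithmetic group over $F$. Its Laplacian has first eigenvalue at least $3/16$ \cite{Vigneras}. Translation lengths are bounded below, and orders of elliptic elements are bounded above, in terms of $F$. By the Margulis lemma, a hyperbolic disc of fixed radius therefore maps to $X$ with bounded multiplicity.

\begin{defn}
The \emph{standard disc} at $\tilde P\in Y(\bar F_v)$ is the following open disc, with a coordinate $t$ that identifies it with $\{|t|<1\}$ and vanishes at $\tilde P$. For finite $v$ it is the component containing $\tilde P$ of the complement of the skeleton. For infinite $v$ it is the hyperbolic disc of a fixed radius smaller than the injectivity radius of $Y_0$.
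\end{defn}

We metrise the canonical bundle of $Y$ by requiring $\|dt\|=1$ at the centre of each standard disc. This is the metric of the dualising sheaf at finite places and a multiple of the Poincar\'e metric at infinite places. It descends to an adelic metric on $\omega$ that does not depend on $\fq$. The same applies to $\omega_0$ and $\omega_1$, and $q^*\omega=\omega_1$. We give $\xi$ the induced metric.

Let $s$ be a local parameter at $P\in X$, and write $s=a_vt^{e_P}+\cdots$ on a standard disc above $P$. The section $s^{1/e_P}ds/s$ of $\omega$ and the product formula give
\begin{equation}\label{eq:kappa}
-\sum_v\log|a_v|_v=e_P\,h_\omega(P).
\end{equation}

\begin{rmk}\label{rmk:discs}
At a finite place, the N\'eron mapping property shows that a standard disc maps into a single residue class of $J$. A canonically metrised bundle has a nowhere vanishing section of constant norm there. In particular the curvature of $\Theta_f$, pulled back to $Y$, is supported on the skeleton. At an infinite place, bounded multiplicity and the mean value inequality give $|f/dt|\ll1$ on every standard disc.
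\end{rmk}

\begin{lemma}\label{lem:omega}
We have $\omega_1=\beta^*\omega_0+\sum_{\fp\mid\fn}C_\fp$. Consequently
\[
h_\omega(y)=\tfrac12\ell+O(1),\qquad h_\omega(P_k)\le\ell+O(1),\qquad \omega^2=(\tfrac32+o(1))\,d\,\ell,
\]
and $h_\omega(q(x_1))=\deg\omega_0\cdot h(j(x_1))+O(\ell)$ for all $x_1\in X_1(\bar F)$.
\end{lemma}

\begin{proof}
By (M1) and (M2) the two metrics differ only along the $C_\fp$. On the annulus $|\varpi|<|a|<1$ at a node, a local parameter of $Y^\fp$ pulls back to $\sum_{i\in\Z}c_ia^i$ with $c_1$ a unit. Its differential $\sum ic_ia^i\,da/a$ vanishes to order at most one along $C_\fp$, where $|a|=|\varpi|$. It vanishes to order at least one by inseparability. This proves the first statement.

The sum $C_\fp+w_\fp C_\fp$ is the whole fibre. Averaging over the $2^r$ points of $X_1$ above $y$, all of which lie over $y_0$, gives $h_\omega(y)$. The other two height estimates are immediate.

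Let $d'$ be the canonical degree of $Y^\fp$ and let $s'$ be the number of nodes. Comparing genera gives $(p+1)d'=2d'+2s'$. Thus $C_\fp^2=-(p-1)d'/2$, while $\beta^*\omega_0$ has degree $pd'$ on $C_\fp$. Hence
\[
\frac{\omega^2}{d}=O(1)+\sum_{\fp\mid\fn}\frac{2p-(p-1)/2}{p+1}\cdot\frac{\log p}{[F:\Q]}=(\tfrac32+o(1))\ell.\qedhere
\]
\end{proof}

\subsection{Heights of Points}

Let $h_f$ be the average of $|(P_k)_f|^2$ over $k\in U/U_1$.

\begin{prop}\label{prop:CM}
We have $|y|^2=\frac u4\ell+O(1)$ and $\sum_fh_f\le\frac12\ell+O(1)$.
\end{prop}

\begin{proof}
Let $P=P_k$ and let $\tilde P\in Y$ lie above it. Define $\varphi_v$ to be zero outside the standard disc at $\tilde P$. On the disc put $\varphi_v=-\log|t|$ for finite $v$, and $\varphi_v=-\log|t|-(1-|t|^2)/2$ for infinite $v$. The sum $G_v$ of the translates of $\varphi_v$ under $\Gal(Y/X)$ is a non-negative Green function for $P$ with non-negative curvature. Let $\widehat P$ be the resulting adelic bundle. By \eqref{eq:kappa},
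\begin{equation}\label{eq:self}
\widehat P^2=-e_Ph_\omega(P)+\sum_v\sum_{\gamma\tilde P\ne\tilde P}\varphi_v(\gamma\tilde P)+\sum_v\int G_v\,c_1(\widehat P)+O(1).
\end{equation}
At finite places $G_v$ vanishes on the skeleton. So Lemma~\ref{lem:omega} gives $\widehat P\cdot\xi=O(1)$ and $\xi^2=O(1)$. Both sums in \eqref{eq:self} are non-negative. Applying \eqref{eq:hodge} to $\widehat P-\xi$, we get $2|P|^2\le e_Ph_\omega(P)+O(1)$. Only $2^r$ cosets $k$ have $e_{P_k}>1$, so the second assertion follows.

For the first assertion we must show that, when $P=y$, the two sums in \eqref{eq:self} and the total energy of $\widehat y-\xi$ are $O(1)$.

The points $\gamma\tilde y$ lie over a fixed finite subset of $Y_0$. Two distinct ones with the same image in $Y_0$ lie in different standard discs. For $v\nmid\fn$ this holds because the cover is \'etale. For $v=\fp\mid\fn$ we may assume that they have the same image in $Y^\fp$. Exactly one point of that fibre reduces outside $C_\fp$. It is fixed by $\mu_u$, so it is one of our two points, and the other reduces to $C_\fp$. By the Schwarz lemma the first sum in \eqref{eq:self} is now bounded by $u$ times the corresponding sum for the fixed finite subset of $Y_0$. The second sum has terms only at infinite places, and these are $O(1)$ by bounded multiplicity.

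At an infinite place, $c_1(\widehat y-\xi)$ has a density of bounded $L^2$-norm, so its energy is $O(1)$ by the spectral gap. At a finite place $v\notin S$ the energy is zero. Indeed both curvatures are supported on the images of the vertices of the skeleton of $Y$, and $\Gal(Y/X)$ permutes these vertices transitively.

Let $v\in S$, and put $m=[Y:X]$. Pulling back to $Y$ multiplies the energy by $m$. The curvature of $\widehat y$ becomes a sum of $m$ unit masses. Edges have bounded stabilisers, so moving each mass to an end of its edge, equivariantly, costs energy $O(m)$. If $v$ divides the level of $\cO$, nothing remains, as in the previous case. If $B$ is ramified at $v$, there remains a measure on the vertices with squared $\ell^2$-norm $O(m)$. The graph is Ramanujan by (M3) and \cite{Blasius}, so this measure also has energy $O(m)$.
\end{proof}

\begin{lemma}\label{lem:theta}
We have $\Theta_f\cdot\omega=d\,h_f+\frac12\ell+O(1)$. In particular $\Theta\cdot\xi\ll\ell$ and $\Theta^2\ll g\ell$.
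\end{lemma}

\begin{proof}
We compute $2^{-r}q^*\Theta_f\cdot\omega_1$ by Lemma~\ref{lem:omega}. The bundle $q^*\Theta_f$ is invariant under each $w_\fp$, so the $C_\fp$ contribute $\ell/2$. Write $\omega_0/\deg\omega_0$ as $\cO(y_0)$ with a fixed Green function $(G_v)_v$. Then $\beta^*\omega_0$ contributes
\[
d\,h_f+2^{-r}\deg\omega_0\sum_v\int_{X_1}(G_v\circ\beta)\,c_1(q^*\Theta_f).
\]
For finite $v$, the function $G_v$ is bounded on the complement in $Y_0$ of the standard discs above $y_0$, and it vanishes there for almost all $v$. The skeleton of $Y$ maps into this complement by (M1) and (M2). So the finite places contribute $O(1)$ by Remark~\ref{rmk:discs}. For infinite $v$, the function $G_v\circ\beta$ is bounded apart from logarithmic singularities at the centres of a family of standard discs of bounded overlap. On each of them $\int\log(1/|t|)\,|f|^2\ll\int|f|^2$, as one sees from the Taylor expansion of $f$. So these places also contribute $O(1)$.

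The last statement follows from Proposition~\ref{prop:CM} and $(\Theta-g\xi)^2\le0$.
\end{proof}

\begin{lemma}\label{lem:large}
Let $x=q(x_1)$ with $h(j(x_1))>N^8$, and put $R=|x|^2$. Then $R\gg N^8$ and $h_\omega(x)=(2+o(1))R$. Moreover $|x_f|^2=(1+o(1))R/g$, uniformly in $f$.
\end{lemma}

\begin{proof}
Let $D=\Theta_f-\xi$. We have $-D^2\le2\Theta\cdot\xi\ll\ell$, so $|[D]|^2\ll\ell$. The metric of $D$ differs from a flat one by functions whose oscillations sum to $O(N^2)$. At infinite places this follows from Remark~\ref{rmk:discs}, the spectral gap and local elliptic estimates. At the places dividing $S\fn$ it holds because the skeleton of $Y$ has total length at most $N^{1+o(1)}$ and carries a curvature of total variation $N^{o(1)}$. At the other places $D$ is flat. Since $h_D(y)=O(\ell)$, we get
\[
|x_f|^2=h_\omega(x)/d+O(\sqrt{\ell R}+N^2).
\]
Now sum over $f$, and use \eqref{eq:genus} and Lemma~\ref{lem:omega}.
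\end{proof}

\section{Distribution of Heights among Eigenforms}\label{sec:forms}

Proposition~\ref{prop:CM} bounds $h_f$ on average. We need the same bound for individual $f$, outside a set of forms that carries almost none of the height of $y$. Let $\eta$ be the quadratic character of $K/F$. A superscript on an $L$-function indicates the finite Euler factors that are omitted.

\subsection{Regular Forms}

The zero density estimate of Thorner-Zaman \cite[Theorem~1.2]{TZ}, with the polynomial bound for the size of the family in \cite[Theorem~A.1]{BTZ}, says the following. The $L$-functions of the cuspidal representations of $\GL_3(\A_F)$ of analytic conductor at most $Q$ have altogether $O((QH)^{A(1-\sigma)})$ zeros with $\Re s>\sigma$ and $|\Im s|\le H$, where $A$ depends only on $F$. The representations $\ad\pi_f$ and $\ad\pi_f\otimes\eta$ are cuspidal of conductor $O(N^2)$. Each determines $\pi_f$ up to a quadratic twist \cite{Ramakrishnan}, which must be unramified at all finite places. So we can fix $0<\delta_0<1/20$ such that, for all but $O(N^{1/10})$ forms $f$,
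\begin{equation}\label{eq:zerofree}
L(s,\ad\pi_f)L(s,\ad\pi_f\otimes\eta)\ne0\quad\text{for }\Re s\ge1-\delta_0,\ |\Im s|\le N.
\end{equation}

\begin{defn}
We call $f$ \emph{regular} if \eqref{eq:zerofree} holds and $\norm\fm_f\ge N^{3/5}$.
\end{defn}

Let $f$ be regular and let $\Pi$ be $\ad\pi_f$ or $\ad\pi_f\otimes\eta$. The Borel-Carath\'eodory and three circles theorems give $L(s,\Pi)\ll N^{o(1)}$ for $\Re s\ge1-\delta_0/2$ and $|\Im s|\le N/2$. The explicit formula shows that primes of norm beyond a fixed power of $\log N$ contribute $O(1)$ to each of the following quantities. Since $\Pi$ is tempered, for $P\le N$ we get
\begin{equation}\label{eq:atone}
\frac{L'}{L}(1,\Pi)\ll\log\log N,\qquad |\log L(1,\Pi)|+\Bigl|\sum_{\norm v\le P}\frac{\lambda_\Pi(v)}{\norm v}\Bigr|\ll\log\log\log N.
\end{equation}

\subsection{Sums over Ideals}

For $\fd\mid\fn$, let $\mathcal C_\fd$ be the quotient of $T(F)\backslash T(\A_{F,f})$ by the elements of the maximal compact subgroup that are trivial modulo $\fd$. For $\fd\neq1$ it has order $u^{-1}\prod_{\fp\mid\fd}(p-1)$. An ideal $(\alpha)$ of $\cO_K$ prime to $S\fd$ is trivial in $\mathcal C_\fd$ if and only if
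\begin{equation}\label{eq:cong}
\alpha\equiv\zeta\bar\alpha\pmod{\fd\cO_K}\quad\text{for some }\zeta\in\mu_u.
\end{equation}
We call such an ideal \emph{diagonal} if it comes from $F$, which is the case when \eqref{eq:cong} can be made an equality, and \emph{off-diagonal} otherwise. Taking the norm of $\alpha-\zeta\bar\alpha$ shows that an off-diagonal ideal has norm $\gg(\norm\fd)^2$.

\begin{lemma}\label{lem:count}
Let $\fc\subset\cO_K$ be an ideal prime to $S\fd$. The number of ideals of norm at most $Z$ that are divisible by $\fc$ and trivial in $\mathcal C_\fd$ is
\[
\ll\frac{Z}{\norm\fc\,\norm\fd}+\Bigl(\frac Z{\norm\fc}\Bigr)^{1/2}.
\]
If $Z\ge(\norm\fc)^2$, the first term alone bounds the number of off-diagonal ones.
\end{lemma}

\begin{proof}
Fix $\zeta$. The $\alpha\in\fc$ satisfying \eqref{eq:cong} form an $\cO_F$-lattice in $K$ of covolume $\asymp\norm\fc\,\norm\fd$. After multiplication by a unit of $F$, a generator lies in a ball of volume $\asymp Z$. If the lattice points in the ball span $K$ over $F$, then a bounded dilate of the ball contains a $\Q$-basis of $K$ made of lattice points. Their number is then bounded by the first term. Otherwise they lie on one $F$-line. Since non-zero lattice points have norm at least $\norm\fc$, their number is then bounded by the second term. Finally, the lattice contains an element with $\alpha=\zeta\bar\alpha$ of norm $\ll(\norm\fc)^2$. So if $Z\ge(\norm\fc)^2$ and there is an off-diagonal point, we are in the first case.
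\end{proof}

For an ideal $\fa$ of $\cO_K$ prime to $S\fn$, put $\lambda(\fa)=\lambda_f(N_{K/F}\fa)$. Then $|\lambda(\fa)|\le\tau(\fa)^2$, where $\tau$ is the divisor function. The next proof follows Erd\H{o}s's method for divisor sums.

\begin{lemma}\label{lem:off}
Let $f$ be regular, $\norm\fd\ge N^{1/2}$ and $Z\le N^3$. Let $\ft\subset\cO_K$ be prime to $S\fd$ with $\norm\ft\le N^{1/10}$. Let $\mathcal A$ be the set of $\fa$ prime to $S\fn$ such that $\norm\fa\le Z$ and $\fa\ft$ is off-diagonal for $\mathcal C_\fd$. Then
\[
\sum_{\fa\in\mathcal A}|\lambda(\fa)|\ll\frac Z{\norm\fd}(\log N)^{1/2+o(1)}.
\]
\end{lemma}

\begin{proof}
Put $Z'=Z/\norm\fd$. We may assume that $\mathcal A$ is not empty, so that $Z\,\norm\ft\gg N$. Lemma~\ref{lem:count} with $\fc=\ft\fe$ gives
\begin{equation}\label{eq:div}
\#\{\fa\in\mathcal A:\fe\mid\fa\}\ll Z'/\norm\fe\qquad\text{for }\norm\fe\le N^{1/3}.
\end{equation}
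Let $P=\exp(\log N/(\log\log N)^2)$. Call an ideal smooth if it involves only primes above rational primes up to $P$. Write $\fa=\fs\fr$, where $\fs$ is the smooth part, so that $\lambda(\fa)=\lambda(\fs)\lambda(\fr)$.

An ideal $\fc$ of norm at most $N^3$ is a product of at most $18$ primes and at most $19$ ideals of norm at most $N^{1/3}$. Hence $\tau(\fc)\ll\tau(\fe)^{19}$ for some $\fe\mid\fc$ with $\norm\fe\le N^{1/3}$. With \eqref{eq:div} and Mertens's theorem this gives
\[
\sum_{\mathcal A}\tau(\fr)^4\ll Z'(\log\log N)^{O(1)},\qquad\sum_{\mathcal A}\tau(\fa)^4\ll Z'(\log N)^{O(1)}.
\]
If $\norm\fs>N^{1/3}$, then $\fa$ has a smooth divisor with norm between $N^{1/6}$ and $N^{1/3}$. By \eqref{eq:div} and Rankin's trick with exponent $1/\log P$, the number of such $\fa$ is $\ll Z'\exp(-(\log\log N)^2/7)$. They are negligible by the Cauchy-Schwarz inequality.

For the remaining $\fa$, \eqref{eq:div} and \eqref{eq:atone} give
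\[
\sum\lambda(\fs)^2\ll Z'\exp\Bigl(\sum_{\substack{\norm v\le P\\ v\nmid S\fn}}\frac{(1+\eta(v))(1+\lambda_f(v^2))}{\norm v}\Bigr)\ll Z'(\log N)^{1+o(1)}.
\]
Another application of the Cauchy-Schwarz inequality finishes the proof.
\end{proof}

\subsection{The Gross-Zagier Formula}

The group $\Gal(\bar K/K)$ acts on the $P_k$ through $\mathcal C_\fn$. For a character $\chi$ of $\mathcal C_\fn$, let $(P_k)_{f,\chi}$ be the corresponding component. Let $L(s,f,\chi)$ be the $L$-function of the base change of $\pi_f$ to $K$, twisted by $\chi$. It has sign $-1$ by the criterion of Tunnell and Saito, because $\chi_v=1$ and $T(F_v)\subset U_v$ at every finite place that does not split in $K$.

The formula of Yuan-Zhang-Zhang \cite[Theorem~1.2]{YZZ} expresses $|(P_k)_{f,\chi}|^2$ as a constant times $L'(\frac12,f,\chi)/L(1,\ad\pi_f)$ times a product of normalised local toric integrals. The normalised integrals are constant at the places prime to $S\fn$. For $v\in S$ the vector is fixed by $T(F_v)$, so the integral before normalisation is constant. Hence there is $c=c(\fn)>0$, independent of $k,f,\chi$, such that
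\begin{equation}\label{eq:GZ}
|(P_k)_{f,\chi}|^2=c\,\frac{(L^{S\fn})'(\frac12,f,\chi)}{L^{S\fn}(1,\ad\pi_f)}\prod_{\fp\mid\fn}\int_{T(F_\fp)}(tk\phi_\fp,k\phi_\fp)\,\chi(t)\,dt.
\end{equation}
Here $\phi_\fp$ is the $U^*_\fp$-invariant unit vector, and the maximal compact subgroup $T_0$ of $T(F_\fp)$ has volume one.

Fix $f$ and $\fp$. Let $\Phi(t)$ be the average of $(tk\phi_\fp,k\phi_\fp)$ over the $p+1$ edges at $o$, and put $\widehat\Phi(\chi)=\int\Phi(t)\chi(t)dt$. A matrix coefficient depends only on the relative position of two edges. So $\Phi$ equals $1$ on the elements of $T_0$ that are trivial modulo $\fp$, and it equals a constant $1-a$ on the rest of $T_0$. It equals a constant $\Phi_n$ on the elements that translate the apartment by $n\ne0$.

If $\pi_f$ is special at $\fp$, the coefficient of two edges whose midpoints are at distance $i$ is $\pm p^{-i}$, and it is $-1/p$ for two edges at $o$. Thus
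\begin{equation}\label{eq:special}
a=1-1/p,\qquad\Phi_n\ll p^{-|n|-1}.
\end{equation}
If $\pi_f$ is unramified at $\fp$, let $\sigma_i\ll(i+1)p^{-i/2}$ be the spherical function at distance $i$, so that $\sigma_1=\lambda_f(\fp)\sqrt p/(p+1)$. The $p-1$ edges off the apartment have coefficient $(1+2\sigma_1+\sigma_2)/(2+2\sigma_1)$ in the second range and $(\sigma_{|n|}+2\sigma_{|n|+1}+\sigma_{|n|+2})/(2+2\sigma_1)$ in the third. Thus
\begin{equation}\label{eq:unram}
a=\tfrac12+O(p^{-1/2}),\qquad\Phi_n=\tfrac12\sigma_{|n|}+O(|n|p^{-(|n|+1)/2}).
\end{equation}
Put $b=a/(p-1)$. Then $\widehat\Phi(\chi)=b$ if $\chi$ is ramified at $\fp$. Otherwise
\[
\widehat\Phi(\chi)=b+1-a+\sum_{n\ne0}\Phi_n\chi(\fP)^n.
\]

We now extend $\widehat\Phi(\chi)$ to a function of $s$, in such a way that all $\chi$ satisfy the same functional equation. Let $i=1$ in the special case and $i=2$ in the unramified case. Put $E_\fp(s,\chi)=b$ if $\chi$ is ramified at $\fp$. Otherwise put
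\[
E_\fp(s,\chi)=L_\fp(\tfrac12+s,f,\chi)\bigl(b+\rho(\chi)p^{-is}+bp^{-2is}\bigr),\qquad\rho(\chi)=\frac{\widehat\Phi(\chi)}{L_\fp(\frac12,f,\chi)}-2b.
\]
Then $E_\fp(0,\chi)=\widehat\Phi(\chi)$, and there is an expansion
\begin{equation}\label{eq:expansion}
E_\fp(s,\chi)=b+\mathbf 1_{\chi_\fp\text{ unramified}}\sum_{m\ge1,\ n\in\Z}c_{m,n}\,\chi(\fP)^np^{-ms}.
\end{equation}
We call a pair $(m,n)$ \emph{secondary}, unless $\pi_f$ is unramified at $\fp$ and $(m,n)=(2,0)$.

\begin{lemma}\label{lem:local}
We have $a+\sum_mc_{m,0}=1$. In the unramified case $c_{2,0}=1-a+O(1/p)$. Moreover
\begin{gather}
|a|+\sum_{m,n}|c_{m,n}|\,p^{1-m/2}=1+O(1/p),\label{eq:l1}\\
\sum_{\mathrm{secondary}}|c_{m,n}|\,(1+p^{1-m/2})\,p^{(m+|n|)/20}\ll p^{-1/4}.\label{eq:tail}
\end{gather}
\end{lemma}

\begin{proof}
The first identity is the constant term in $\chi(\fP)$ of $E_\fp(0,\chi)=\widehat\Phi(\chi)$. Write $\rho(\chi)=\sum\rho_n\chi(\fP)^n$.

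In the special case the Euler factor is $\prod_\pm(1-\epsilon\chi(\fP)^{\pm1}p^{-1-s})^{-1}$ with $\epsilon=\pm1$. By \eqref{eq:special} we have $b=1/p$ and $\rho_n\ll p^{-1-\max(1,|n|)}$.

In the unramified case the Euler factor is a product of four factors of the form $(1-\theta\chi(\fP)^{\pm1}p^{-1/2-s})^{-1}$ with $|\theta|=1$. Its linear term is $\lambda_f(\fp)(\chi(\fP)+\chi(\fP)^{-1})p^{-1/2-s}$. By \eqref{eq:unram} the terms of size $p^{-1/2}$ cancel in $\rho_{\pm1}$. Thus $\rho_0=1-a+O(1/p)$, and $\rho_n\ll|n|p^{-\max(2,|n|)/2}$ for $n\ne0$.

Multiplying out, the sums $\sum_n|c_{m,n}|$ over secondary pairs have the following sizes for $m=1$, $m=2$ and $m\ge3$. In the special case they are $O(p^{-2})$, $O(p^{-1})$ and $O(mp^{1-m})$. In the unramified case they are $O(p^{-3/2})$, $O(p^{-1})$ and $O(m^3p^{1-m/2})$. This gives \eqref{eq:l1}. The same expansion gives \eqref{eq:tail}; the largest terms have $(m,n)=(3,\pm1)$ and size $O(p^{-3/10})$.
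\end{proof}

\subsection{The First Moment}

\begin{prop}\label{prop:moment}
There is $c'=c\,N^{o(1)}>0$, independent of $f$, such that for regular $f$
\[
h_f=c'\bigl(\log N+\log\norm\fm_f+o(\log N)\bigr).
\]
\end{prop}

\begin{proof}
Let $\gamma(s)$ be the product of the gamma factors, the Euler factors at $S$ and the conductor factors prime to $\fn$ of $L(\frac12+s,f,\chi)$, scaled so that $\gamma(0)=1$. It does not depend on $\chi$. It is holomorphic for $\Re s\ge-1/4$ and decays exponentially in vertical strips, uniformly in $f$. The conductor at $\fp$ is $p^4$ if $\chi$ is ramified there. Otherwise it is $p^2$ or $1$, according as $\pi_f$ is special or unramified. Hence
\[
\Xi(s,\chi)=\gamma(s)N^{2s}L^{S\fn}(\tfrac12+s,f,\chi)\prod_{\fp\mid\fn}E_\fp(s,\chi)
\]
is entire and odd. By \eqref{eq:GZ},
\[
\frac{L^{S\fn}(1,\ad\pi_f)}{c}\,h_f=\sum_\chi\Xi'(0,\chi)=\sum_\chi\frac1{\pi\sqrt{-1}}\int_{(2)}\Xi(s,\chi)\frac{ds}{s^2}.
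\]
Insert \eqref{eq:expansion} and the Rankin-Selberg identity
\[
L^{S\fn}(s,f,\chi)=L^{S\fn}(2s,\eta)\sum_{(\fa,S\fn)=1}\chi(\fa)\lambda(\fa)\,\norm\fa^{-s}.
\]
A term of the product of the expansions \eqref{eq:expansion} is given by the product $\fd$ of the primes at which $b$ is chosen, and by a pair $(m,n)$ for each $\fp\mid\fn/\fd$. Put $M=N^2/\prod p^m$ and $\ft=\prod\fP^n$, where $\fP^n$ means $\bar\fP^{|n|}$ if $n<0$. By orthogonality this term contributes
\begin{equation}\label{eq:term}
|\mathcal C_\fd|\prod_{\fp\mid\fd}b\prod_{\fp\mid\fn/\fd}c_{m,n}\sum_{\fa\ft=1\text{ in }\mathcal C_\fd}\frac{\lambda(\fa)}{\norm\fa^{1/2}}\,\Psi\Bigl(\frac{\norm\fa}M\Bigr),
\end{equation}
where
\[
\Psi(z)=\frac1{\pi\sqrt{-1}}\int_{(2)}\gamma(s)L^{S\fn}(1+2s,\eta)z^{-s}\frac{ds}{s^2}\ll_\theta z^{-\theta}\qquad(0<\theta\le2).
\]
Note that $|\mathcal C_\fd|\prod_{\fp\mid\fd}|b|\le\prod_{\fp\mid\fd}|a|$ and that $M^{1/2}/\norm\fd=\prod_{\fp\mid\fn/\fd}p^{1-m/2}$.

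Call a term \emph{long} if the product of $p^{m+|n|}$ over its secondary pairs exceeds $N^{1/10}$. By Lemma~\ref{lem:count} the inner sum of \eqref{eq:term}, taken with absolute values, is at most $N^{o(1)}(1+M^{1/2}/\norm\fd)$. By \eqref{eq:tail} the long terms contribute $O(N^{-1/200+o(1)})$ altogether.

The other terms have $\norm\ft\le N^{1/10}$ and $\norm\fd\ge N^{-1/10}\norm\fm_f\ge N^{1/2}$. Split the off-diagonal part of the inner sum into dyadic ranges. Use Lemma~\ref{lem:off} for $\norm\fa\le N^3$ and Lemma~\ref{lem:count} beyond, together with $\Psi(z)\ll\min(z^{-1/4},z^{-2})$. The result is $\ll(\log N)^{1/2+o(1)}M^{1/2}/\norm\fd$. By \eqref{eq:l1} the off-diagonal parts contribute $O((\log N)^{1/2+o(1)})$ altogether.

A diagonal ideal occurs only when $\ft=1$ and $\fa=\fb\cO_K$. We restore the diagonal parts of the long terms, with the error already estimated. The diagonal then equals
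\[
\frac1{u\pi\sqrt{-1}}\int_{(2)}\gamma(s)N^{2s}\frac{L^{S\fn}(1+2s,\eta)L^{S\fn}(1+2s,\ad\pi_f)}{\zeta_F^{S\fn}(2+4s)}\prod_{\fp\mid\fn}D_\fp(s)\,\frac{ds}{s^2},
\]
where $D_\fp(s)=a+\sum_mc_{m,0}p^{-ms}$. Move the line to $\Re s=-\delta_0/4$. There $N^{2s}\prod D_\fp(s)\ll N^{o(1)}\norm\fm_f^{-\delta_0/2}$, so the new integral saves a power of $N$. By Lemma~\ref{lem:local} we have $D_\fp(0)=1$. Up to $O(p^{-1/4}\log p)$, the derivative $D_\fp'(0)$ is $0$ for $\fp\mid\fm_f$ and $-\log p$ otherwise. With \eqref{eq:atone}, the pole at $s=0$ contributes
\[
\frac{2L^{S\fn}(1,\eta)}{u\,\zeta_F^{S\fn}(2)}\,L^{S\fn}(1,\ad\pi_f)\bigl(\log N+\log\norm\fm_f+o(\log N)\bigr).
\]
The two $L$-values and their inverses are at most $(\log\log N)^{O(1)}$, so all the earlier errors are absorbed.
\end{proof}

\begin{thm}\label{thm:forms}
For regular $f$ we have $\Theta_f\cdot\omega\le(\frac32+o(1))\ell$. For all $f$ we have $|y_f|^2=o(1)$, and the sum of $|y_f|^2$ over the forms that are not regular is $o(1)$.
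\end{thm}

\begin{proof}
The number of $f$ with $\fm_f=\fm$ is at most the genus of $X_0(\fm)$, which is at most $N^{o(1)}\norm\fm$. So all but $o(g)$ forms are regular and satisfy $\norm\fm_f=N^{1-o(1)}$. Summing Proposition~\ref{prop:moment} over them and using Proposition~\ref{prop:CM}, we get
\[
2c'g\log N\le(\tfrac12+o(1))\ell.
\]
Thus $h_f\le(\frac12+o(1))\ell/g$ for every regular $f$. The first assertion follows from Lemma~\ref{lem:theta} and \eqref{eq:genus}.

We have also shown that $c\le N^{-1+o(1)}$. Apply \eqref{eq:GZ} with $k=1$ and $\chi=1$. Each local integral is $O(1)$. We have $L(1,\ad\pi_f)\ge N^{-o(1)}$, effectively, because $\pi_f$ has no CM \cite{HL,Banks}. The convexity bound now gives $|y_f|^2\le N^{-1+o(1)}\norm\fm_f^{1/2}$. So the forms with $\norm\fm_f<N^{3/5}$ contribute at most $N^{-1/10+o(1)}$, and those that violate \eqref{eq:zerofree} contribute at most $N^{-2/5+o(1)}$.
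\end{proof}

\section{Vojta's Inequality}\label{sec:vojta}

For a divisor or a bundle $V$ on $X\times X$, write $d_1(V)$ and $d_2(V)$ for its degrees on $X\times\{\mathrm{pt}\}$ and $\{\mathrm{pt}\}\times X$. On this surface, a product of two factors is a geometric intersection number and a product of three is an arithmetic one. Let $s_1$ and $s_2$ be local parameters at $y$ and at a point $x\in X(K)$.

\subsection{A Zero Estimate}

The following is a one-point form of Vojta's version of Dyson's lemma \cite{Vojta89}.

\begin{lemma}\label{lem:dyson}
Let $D$ be an effective divisor on $X\times X$ and let $0<a_i\le d_i(D)$. Suppose that every monomial $s_1^{i_1}s_2^{i_2}$ in a local equation of $D$ at $(y,x)$ has $i_1/a_1+i_2/a_2\ge1$. Then $a_1a_2\le D^2+(2g-1)d_2(D)^2$.
\end{lemma}

\begin{proof}
Let $\nu$ be the monomial valuation with $\nu(s_i)=1/a_i$. Two curves $C,C'$ without a common component meet at $(y,x)$ with multiplicity at least $a_1a_2\nu(C)\nu(C')$.

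Let $C$ be irreducible and not a fibre. The derivative of its equation in the first variable is a non-zero section over $C$ of $\cO(C)\otimes\mathrm{pr}_1^*K_X$. Its valuation is at least $\nu(C)-1/a_1$. Therefore
\[
C^2+(2g-2)d_2(C)\ge a_1a_2\nu(C)^2-a_2\nu(C)\ge a_1a_2\nu(C)^2-d_2(C).
\]
Write $D=\sum m_CC$. Since $\nu(D)\ge1$, we get
\[
D\cdot C\ge a_1a_2\nu(C)-(2g-1)m_Cd_2(C).
\]
If $C$ is a fibre, then $D\cdot C\ge a_1a_2\nu(C)$ because $a_i\le d_i(D)$. Multiply by $m_C$ and sum, noting that $\sum m_C^2d_2(C)\le d_2(D)^2$.
\end{proof}

\subsection{A Slope Inequality}

Put $\kappa_1=e_yh_\omega(y)$ and $\kappa_2=e_xh_\omega(x)$, and assume that both are positive.

\begin{prop}\label{prop:slope}
Let $V=L_1-L_2$, where $L_1$ and $L_2$ are nef adelic $\Q$-line bundles on $X\times X$. Suppose that $V^2=2\delta>0$, and put
\[
\sigma=\sqrt{2\kappa_1\kappa_2\,(\delta+g\,d_2(V)^2)}.
\]
Suppose that, on the product of the standard discs above $y$ and $x$ at each place $v$, the bundle $V$ has a nowhere vanishing section whose logarithmic norm has oscillation at most $b_v$. Put $b=\sum_vb_v$. If $\sigma\le\kappa_id_i(V)$ for $i=1,2$ and $h_V(y,x)+b\le0$, then
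\[
\frac{L_1^3-3L_1^2L_2}{6}\le\delta\,\bigl(h_V(y,x)+b\bigr)+\frac{\sigma^3}{3\kappa_1\kappa_2}.
\]
\end{prop}

\begin{proof}
Let $n$ be large and divisible. Give $H^0(nV)$ the supremum norms, and let $\widehat\chi_n$ be the normalised logarithm of the volume of the adelic unit ball. Yuan's arithmetic Siu inequality \cite[Theorem~2.2]{Yuan08} states that
\[
\widehat\chi_n\ge(L_1^3-3L_1^2L_2)\,n^3/6+o(n^3).
\]
It is stated there for ample Hermitian bundles. It passes to nef adelic ones by adding a small ample bundle to both $L_i$ and approximating the metrics uniformly.

Order the monomials $s_1^{i_1}s_2^{i_2}$ by their weight $i_1\kappa_1+i_2\kappa_2$, breaking ties lexicographically. Filter $H^0(nV)$ by the first monomial that occurs. By Lemma~\ref{lem:dyson} with $a_i=n\sigma/\kappa_i$, the first monomial of a non-zero section has weight less than $n\sigma$.

The coefficient of the first monomial lies in the fibre of $nV$ at $(y,x)$, tensored with powers of the two cotangent lines. Give these lines the norms $\|ds_i\|_v=|a_v|_v$ of \eqref{eq:kappa}. The resulting line has arithmetic degree $nh_V(y,x)+i_1\kappa_1+i_2\kappa_2$. No proper divisor of the first monomial occurs in the section. So Cauchy's inequality on the product of the discs shows that the coefficient map has norm at most $e^{nb_v}$ at $v$. The slope inequality \cite{Bost} gives
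\[
\widehat\chi_n\le\sum\bigl(n(h_V(y,x)+b)+i_1\kappa_1+i_2\kappa_2\bigr)+o(n^3),
\]
where the sum is over the first monomials of sections. There are at least $(\delta+o(1))n^2$ of them by the Riemann-Roch theorem. The sum of the weights of all monomials of weight less than $n\sigma$ is $(\sigma^3/(3\kappa_1\kappa_2)+o(1))n^3$. Now let $n\to\infty$.
\end{proof}

\subsection{The Height Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $x\in X(K)$ has $e_x=1$ and $h(j(x_1))>N^8$. Put $R=|x|^2$ and $H=|y|^2$. We write $\sim$ for equality up to a factor $1+o(1)$. By Lemma~\ref{lem:omega}, Proposition~\ref{prop:CM} and Lemma~\ref{lem:large},
\[
H\sim\tfrac u4\ell,\qquad\kappa_1\sim2H,\qquad\kappa_2\sim2R,\qquad|x_f|^2\sim R/g,\qquad R\gg N^8.
\]

\emph{The weights.} By \eqref{eq:rank}, for each regular $f$ there is $\nu_f\in\R$ with $\nu_fx_f=\frac23y_f$. Put $\nu_f=0$ for the other $f$, and regard $\nu=(\nu_f)$ as a real endomorphism of $J$. Define
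\[
\varepsilon=\sum_f\nu_f^2,\qquad m_f=\nu_f^2/\varepsilon,\qquad\Theta_m=\sum_fm_f\Theta_f,\qquad\delta=\frac\varepsilon{2g}.
\]
By Theorem~\ref{thm:forms},
\[
\langle\nu y,x\rangle\sim\tfrac23H,\qquad\varepsilon R/g\sim\tfrac49H,\qquad\delta R\sim\tfrac29H,\qquad\varepsilon\le N^{-7+o(1)}.
\]
The bundle $\Theta_m$ is nef of degree one, and $(\Theta_m-\xi)^2\le0$ by \eqref{eq:hodge}. Theorem~\ref{thm:forms} and Lemma~\ref{lem:omega} give
\begin{equation}\label{eq:curve}
\Theta_m^2-(\Theta_m-\xi)^2=\frac{2\,\Theta_m\cdot\omega}d-\frac{\omega^2}{d^2}\le\Bigl(\frac34+o(1)\Bigr)\frac\ell g.
\end{equation}
So the right-hand side bounds both $\Theta_m^2$ and $-(\Theta_m-\xi)^2$.

\emph{The bundle.} Superscripts $(1)$ and $(2)$ denote pull-back from the two factors. Let $L_1$ be the pull-back from $J\times J$ of the canonically metrised bundle whose height at $(z,z')$ is
\[
\sum_f\bigl(m_f|z_f|^2-2\nu_f\langle z_f,z'_f\rangle+\varepsilon|z'_f|^2\bigr)+\delta|z'-x|^2.
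\]
It is nef because $m_f\varepsilon=\nu_f^2$. Let $L_2=(\varepsilon+\delta)(1-1/g)\Theta^{(2)}$. Then
\[
V=L_1-L_2=\Theta_m^{(1)}+\frac{\varepsilon+\delta}g\,\Theta^{(2)}-W+\delta R.
\]
Here $W$ has height $2\langle\nu z+\delta x,z'\rangle$, and a real number stands for the trivial bundle with that constant height.

The bundles $L_i$ have real coefficients. They are limits of nef $\Q$-bundles inside a finite-dimensional space of canonically metrised bundles, on which all the quantities in Proposition~\ref{prop:slope} are continuous. So the proposition applies to $V$ once its inequalities are checked strictly.

Geometrically $W^2=-2\sum\nu_f^2$. Therefore
\[
d_1(V)=1,\qquad d_2(V)=\varepsilon+\delta,\qquad V^2=2\delta.
\]
Since $g\varepsilon^2=o(\delta)$, we have $\sigma^2\sim8H\delta R$, that is, $\sigma\sim\frac43H$. Thus $\sigma/\kappa_1\sim\frac23<d_1(V)$ and $\sigma/\kappa_2\sim3\delta<d_2(V)$. By Remark~\ref{rmk:discs} we may take $b_v=0$ at finite places. At an infinite place the logarithm of a canonical metric is a Hermitian form in the Abelian integrals of the forms $f$, which are bounded on standard discs. Hence $b\ll1+g\varepsilon\ll1$. Finally $\sum m_f|y_f|^2=o(1)$ by Theorem~\ref{thm:forms}, so
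\begin{equation}\label{eq:hV}
h_V(y,x)=o(1)+\frac{(\varepsilon+\delta)R}g-2\langle\nu y,x\rangle-\delta R\sim-\frac{10}9H.
\end{equation}

\emph{The self-intersection.} Let $\mathcal N=\Theta^{(1)}+\Theta^{(2)}+1$. By Lemma~\ref{lem:theta} we have $\mathcal N^3\le N^{2+o(1)}$. For an absolute constant $C$, the bundles $C\mathcal N\pm\Theta_m^{(1)}$, $C\mathcal N\pm\Theta^{(2)}$ and $C\mathcal N\pm W/\sqrt\varepsilon$ are nef. For the last of these we use $|\nu_f|\le\sqrt\varepsilon$ and $\delta^2R\le\varepsilon$. So every triple product of $\Theta_m^{(1)}$, $\Theta^{(2)}$ and $W/\sqrt\varepsilon$ is $O(\mathcal N^3)$. Expanding $V^3$, we find
\[
V^3=3(\varepsilon+\delta)\Theta_m^2+3\,\Theta_m^{(1)}W^2+6\delta^2R+O(\varepsilon^{3/2}N^{2+o(1)}).
\]

The bundle $W$ is the pull-back under $z\mapsto\nu z+\delta x$ of the Poincar\'e bundle on $J\times X$. The Deligne pairing of the Poincar\'e bundle with itself is a bundle on $J$ that is multiplied by $4$ under $[2]^*$, so its metric is canonical. Its height at $a$ is $-2|a|^2$ by \eqref{eq:hodge}. Hence
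\[
\Theta_m^{(1)}W^2=-2\,\Theta_m\cdot(\varepsilon\Theta_m+\delta F_{\nu x}+\delta^2R).
\]
We have $\xi\cdot F_{\nu x}=0$. By \eqref{eq:hodge}, \eqref{eq:curve} and the Cauchy-Schwarz inequality,
\[
|\Theta_m\cdot F_{\nu x}|^2\le-(\Theta_m-\xi)^2\cdot2|\nu x|^2\ll\ell^2/g.
\]
Also $L_1^3-3L_1^2L_2=V^3-3L_1L_2^2$, and $L_1L_2^2\le(\varepsilon+\delta)^2\Theta^2$. All the error terms are $o(\delta)$, because $\varepsilon\le N^{-7+o(1)}$ and $\delta=\varepsilon/2g$. The terms $\delta^2R$ cancel, and we are left with
\begin{equation}\label{eq:cube}
\frac{L_1^3-3L_1^2L_2}{6\delta}=-g\,\Theta_m^2+o(\ell).
\end{equation}

\emph{Conclusion.} Divide the inequality of Proposition~\ref{prop:slope} by $\delta$. Its last term becomes $\sim\frac23\sigma\sim\frac89H$. With \eqref{eq:hV} and \eqref{eq:cube} we obtain
\begin{equation}\label{eq:nine}
\tfrac29H\le g\,\Theta_m^2+o(\ell).
\end{equation}
By \eqref{eq:curve} this gives $u/18\le3/4+o(1)$, that is, $u\le27/2+o(1)$. Since $u\ge14$, the norm $N$ is effectively bounded.
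\end{proof}

\begin{rmk}\label{rmk:limits}
The number $g\Theta_m^2/2$ is the height of the curve $X$ with respect to $g\Theta_m$. So \eqref{eq:nine} says that a very large rational point can exist only if $|y|^2$ is at most about nine times the height of the curve. On the classical curves $X_0^*(N)$ elliptic points have order at most $6$, so the same computation gives no contradiction there. Proving that non-CM points do not exist at all would require a much smaller exponent than ours, and Lemma~\ref{lem:dyson} is too weak in that range. We prove nothing about either question.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{ADK} N.~Ad\v{z}aga, M.~Derickx, and T.~Keller, \emph{Semi-stable models, local heights and quadratic Chabauty for $X_0(N)^*$}, arXiv:2609.40207.

\bibitem{Alpoge} L.~Alp\"oge, \emph{Modularity and effective Mordell I}, arXiv:2109.07917.

\bibitem{AHS} E.~Assaf, S.~Hashimoto, and A.~Shnidman, \emph{Exceptional points on Atkin-Lehner quotients}, arXiv:2609.00516.

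\bibitem{Banks} W.~D. Banks, \emph{Twisted symmetric-square $L$-functions and the nonexistence of Siegel zeros on $\GL(3)$}, Duke Math. J. \textbf{87} (1997) 343--353.

\bibitem{BP} Yu.~Bilu and P.~Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. (2) \textbf{173} (2011) 569--584.

\bibitem{Blasius} D.~Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative geometry and number theory, 35--56, Vieweg (2006).

\bibitem{Bombieri} E.~Bombieri, \emph{On the Thue-Siegel-Dyson theorem}, Acta Math. \textbf{148} (1982) 255--296.

\bibitem{Bost} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001) 161--221.

\bibitem{BTZ} F.~Brumley, J.~Thorner, and A.~Zaman, \emph{Zeros of Rankin-Selberg $L$-functions at the edge of the critical strip}, J. Eur. Math. Soc. \textbf{24} (2022) 1471--1541.

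\bibitem{Carayol} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. \textbf{59} (1986) 151--230.

\bibitem{Elkies} N.~D. Elkies, \emph{On elliptic $K$-curves}, in Modular curves and abelian varieties, Progr. Math. \textbf{224}, 81--91, Birkh\"auser (2004).

\bibitem{GM} X.~Guitart and S.~Molina, \emph{Parametrization of abelian $K$-surfaces with quaternionic multiplication}, C. R. Math. Acad. Sci. Paris \textbf{347} (2009) 1325--1330.

\bibitem{HL} J.~Hoffstein and P.~Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. (2) \textbf{140} (1994) 161--181.

\bibitem{Nekovar} J.~Nekov\'a\v{r}, \emph{The Euler system method for CM points on Shimura curves}, in $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. \textbf{320}, 471--547 (2007).

\bibitem{Parent} P.~Parent, \emph{Heights on squares of modular curves}, Algebra Number Theory \textbf{12} (2018) 2065--2122.

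\bibitem{Ramakrishnan} D.~Ramakrishnan, \emph{Modularity of the Rankin-Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. (2) \textbf{152} (2000) 45--111.

\bibitem{RV} G.~R\'emond and E.~Viada, \emph{Probl\`eme de Mordell-Lang modulo certaines sous-vari\'et\'es ab\'eliennes}, Int. Math. Res. Not. (2003), no.~35, 1915--1931.

\bibitem{Ribet} K.~A. Ribet, \emph{Abelian varieties over $\mathbf Q$ and modular forms}, in Algebra and topology 1992 (Taej\u{o}n), 53--79 (1992).

\bibitem{RT} G.~Ricotta and N.~Templier, \emph{Comportement asymptotique des hauteurs des points de Heegner}, J. Th\'eor. Nombres Bordeaux \textbf{21} (2009) 743--755.

\bibitem{Shimura} G.~Shimura, \emph{Construction of class fields and zeta functions of algebraic curves}, Ann. of Math. (2) \textbf{85} (1967) 58--159.

\bibitem{Takeuchi} K.~Takeuchi, \emph{Commensurability classes of arithmetic triangle groups}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{24} (1977) 201--212.

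\bibitem{TZ} J.~Thorner and A.~Zaman, \emph{An unconditional $\GL_n$ large sieve}, Adv. Math. \textbf{378} (2021) 107529.

\bibitem{Vigneras} M.-F. Vign\'eras, \emph{Quelques remarques sur la conjecture $\lambda_1\ge1/4$}, in S\'eminaire de th\'eorie des nombres, Paris 1981--82, Progr. Math. \textbf{38}, 321--343 (1983).

\bibitem{Vojta89} P.~Vojta, \emph{Dyson's lemma for products of two curves of arbitrary genus}, Invent. Math. \textbf{98} (1989) 107--113.

\bibitem{Vojta91} P.~Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. (2) \textbf{133} (1991) 509--548.

\bibitem{Wu} C.~Wu, \emph{Virtual Abelian varieties of $\GL_2$-type}, arXiv preprint (2015).

\bibitem{YYZ26} J.~Yu, X.~Yuan, and S.~Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, arXiv:2602.01820.

\bibitem{Yuan08} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. \textbf{173} (2008) 603--649.

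\bibitem{YuanVojta} X.~Yuan, \emph{On Vojta's proof of the Mordell conjecture}, preprint.

\bibitem{YZ} X.~Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. \textbf{367} (2017) 1123--1171.

\bibitem{YZZ} X.~Yuan, S.-W. Zhang, and W.~Zhang, The Gross-Zagier formula on Shimura curves, Ann. of Math. Stud. \textbf{184}, Princeton University Press (2013).

\bibitem{Zhang95} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995) 281--300.

\bibitem{Zhang01} S.-W. Zhang, \emph{Heights of Heegner points on Shimura curves}, Ann. of Math. (2) \textbf{153} (2001) 27--147.

\bibitem{R1} \emph{Local heights on non-split Cartan modular curves}, arXiv:2612.35425.

\bibitem{R2} \emph{On effective integral points in abelian varieties minus several ample divisors}, arXiv:2612.40668.

\end{thebibliography}

\end{document}
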